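\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A group with two Furstenberg entropies]{A group on which Furstenberg entropy takes only two values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a finitely supported generating probability measure on a group $G$. The Furstenberg entropy of an ergodic $(G,\mu)$-stationary space lies between zero and the random walk entropy, and the realization problem asks which values occur.

We construct a finitely generated simple group on which, for every such $\mu$, the random walk entropy is positive and no intermediate value occurs. Each ergodic stationary space of this group either preserves its measure or is a measure preserving extension of the Furstenberg-Poisson boundary. It is essentially free unless it is a point.

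As a corollary, there are hyperbolic groups whose nonzero entropies all lie within an arbitrarily small fraction of the maximum.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Fix a group $G$ and a probability measure $\mu$ whose support is finite and generates $G$ as a semigroup. A $G$-space $(X,\nu)$ is stationary if $\mu*\nu=\nu$, and its Furstenberg entropy $h_\mu(X,\nu)$ records how far $\nu$ is from being invariant. This number lies between $0$ and the random walk entropy $h(G,\mu)$. Measure preserving actions attain the lower end, and the Furstenberg-Poisson boundary attains the upper end. The realization problem, which goes back to Nevo and Zimmer~\cite{NZ00}, asks for the {\it entropy spectrum} of $(G,\mu)$: the set of values taken on ergodic spaces.

For free groups every value occurs~\cite{Bo,HY,BZ}. The Abramov formula of Hartman, Lima and Tamuz~\cite{HLT}, which compares the entropies of a group and a finite index subgroup, helps to carry realization results over to virtually free groups~\cite{HT,RY}. In the other direction, property (T) makes $0$ an isolated point of the spectrum~\cite{Ne}. Higher rank imposes further restrictions~\cite{NZ02,BH}. For lattices these are proved for measures whose boundary is a flag variety with its Lebesgue measure class, and even then the spectrum of a lattice in $SL_d(\mathbb{R})$ contains intervals~\cite{BZ}.

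Our main result is that a group can exclude all intermediate values, for all finitely supported walks at once.

\begin{theorem}[Entropy dichotomy]\label{thm main}
There is an infinite, two-generated, torsion-free simple group $\Gamma$ with property (T) such that, for every finitely supported generating probability measure $\mu$ on $\Gamma$, we have $h(\Gamma,\mu)>0$ and the entropy spectrum of $(\Gamma,\mu)$ is
\begin{align*}
\{0,\ h(\Gamma,\mu)\}.
\end{align*}
\end{theorem}

The measure need not be symmetric. We know of no earlier example of a finitely supported random walk of positive entropy whose spectrum is finite. The stationary spaces of $\Gamma$ can be described as follows.

\begin{theorem}[Structure of stationary spaces]\label{thm structure}
Let $\Gamma$ and $\mu$ be as in Theorem~\ref{thm main}, and let $(X,\nu)$ be an ergodic $(\Gamma,\mu)$-stationary space.
\begin{enumerate}
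\item[(a)] Either $\nu$ is invariant, or $(X,\nu)$ is a measure preserving extension of the Furstenberg-Poisson boundary of $(\Gamma,\mu)$.
\item[(b)] The action is essentially free, unless $X$ is a point.
\end{enumerate}
In particular the boundary has no factors other than itself and a point, and every $\mu$-stationary random subgroup of $\Gamma$ is almost surely $\{e\}$ or $\Gamma$.
\end{theorem}

In higher rank, the counterparts of these statements are the Nevo-Zimmer structure theorem~\cite{NZ02} and its version for lattices~\cite{BH}, the Margulis factor theorem~\cite{Ma}, and the Stuck-Zimmer theorem~\cite{SZ}. Those results use an ambient Lie group and an explicit boundary. Here we have neither, and $\mu$ is subject to no condition besides finite support. Boundaries without proper factors were found by Bj\"orklund, Hartman and Oppelmayer~\cite{BHO}, for particular walks on solvable groups. Maximality of the entropy has also been derived from temperedness of the Koopman representation, for groups with rapid decay~\cite{ADSW}. We make no assumption on that representation.

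The group $\Gamma$ is a limit of hyperbolic groups, and these inherit an approximate dichotomy.

\begin{corollary}\label{cor hyperbolic}
For every $\eps>0$ there is a non-elementary torsion-free hyperbolic group $G$, with a finitely supported symmetric generating measure $\mu$, whose entropy spectrum is contained in
\begin{align*}
\{0\}\cup\big[(1-\eps)h(G,\mu),\ h(G,\mu)\big].
\end{align*}
\end{corollary}

The idea of the proof is the following. Suppose that the steps of a walk are nearly uniform on $K$ letters, and that $X$ has entropy $\beta\log K$. Then a point of $X$ has about $K^{(1-\beta)j}$ plausible pasts of length $j$. Impose almost $K^n$ random relations $w=w'$ between words of length $n$, and view each as an edge joining the first $3n/4$ letters of $w$ to those of $w'$. If $0<\beta<1$, the plausible pasts form a sparse set of vertices that spans more edges than a random graph allows. This is close in spirit to \.Zuk's proof of property (T) for random groups~\cite{Zu}, with expansion of small sets in place of an eigenvalue bound. The group survives so many relations by a theorem of Ollivier~\cite{Ol04}, which extends Gromov's density theorem~\cite{Gr}.

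A general walk is far from uniform. We therefore stop it when its position first becomes unlikely. The resulting hitting measures are nearly uniform on one alphabet that serves all walks, and an Abramov formula transfers the conclusion back to $\mu$. Finite support is needed at this step, and we make no claim about infinitely supported measures.

Section~\ref{sec prelim} fixes notation and states the results that we quote. The group is constructed in Section~\ref{sec construction}. Section~\ref{sec hitting} introduces the hitting measures and treats stabilizers, Section~\ref{sec dichotomy} completes the proofs of the two theorems, and Section~\ref{sec hyperbolic} proves the corollary. A lemma on random words is deferred to Appendix~\ref{appendix}.

\section{Preliminaries}\label{sec prelim}

\subsection{Stationary spaces and Furstenberg entropy}

Let $\mu$ be a finitely supported generating measure on $G$. Write $g_1,g_2,\ldots$ for independent increments of law $\mu$, and $Z_n=g_1\cdots g_n$. With $H$ denoting Shannon entropy,
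\begin{align*}
h(G,\mu)=\lim_n H(\mu^n)/n=\inf_n H(\mu^n)/n.
\end{align*}

Let $(X,\nu)$ be a stationary standard probability space. The measure $\nu$ is quasi-invariant, and we put
\begin{align*}
f_x(g)=\frac{dg\nu}{d\nu}(x),\qquad \rho(g,x)=\log f_{gx}(g),\qquad \varphi(g)=\int_X\rho(g,x)\,d\nu(x).
\end{align*}
The {\it Furstenberg entropy} is $h_\mu(X,\nu)=\sum_g\mu(g)\varphi(g)$. Since $G$ is countable, we may discard a null set and assume that the identities below hold everywhere. The first is the cocycle relation
\begin{equation}\label{eq cocycle}
\rho(gg',x)=\rho(g,g'x)+\rho(g',x).
\end{equation}
Next, if $\theta$ is a finitely supported probability measure with $\theta*\nu=\nu$, then
\begin{equation}\label{eq sum}
\sum_g\theta(g)f_x(g)=1.
\end{equation}
Thus $\rho(g,x)\le-\log\theta(g)$. Apply this to powers of $\mu$, at $g$ and at $g^{-1}$. By Eq.~\ref{eq cocycle} we obtain a constant $C_0=C_0(\mu)$ with
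\begin{equation}\label{eq lipschitz}
|\rho(g,x)|\le C_0\qquad\text{for }g\in\supp\mu,\ x\in X.
\end{equation}

We use the following classical facts. The entropy $h_\mu(X,\nu)$ vanishes exactly when $\nu$ is invariant. It is at most $h(G,\mu)$, with equality for the Furstenberg-Poisson boundary $(B,\nu_B)$~\cite{KV}. If $G$ is non-amenable, then $h(G,\mu)>0$~\cite{KV} and $\max_g\mu^n(g)$ decays exponentially~\cite{Da}.

By stationarity, the increments can be coupled with points $x_0,x_1,\ldots$ of $X$ so that
\begin{align*}
x_{n-1}=g_nx_n,\qquad x_n\text{ has law $\nu$ and is independent of }g_1,\ldots,g_n.
\end{align*}
The sequence $(g_n,x_n)$ is stationary. By the random ergodic theorem it is ergodic when $X$ is. In that case Eq.~\ref{eq cocycle} and Birkhoff's theorem give
\begin{equation}\label{eq birkhoff}
\frac1n\rho(Z_n,x_n)=\frac1n\sum_{i=1}^n\rho(g_i,x_i)\longrightarrow h_\mu(X,\nu)\qquad\text{almost surely.}
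\end{equation}

\subsection{Spaces of maximal entropy}

A factor map is a {\it measure preserving extension} if the Radon-Nikodym derivatives of the larger space are pulled back from the smaller one. The next lemma is standard, and we recall its proof.

\begin{lemma}\label{lemma maximal}
If $h_\mu(X,\nu)=h(G,\mu)$, then $(X,\nu)$ is a measure preserving extension of $(B,\nu_B)$. If in addition $X$ is a factor of $B$, then $X$ is isomorphic to $B$.
\end{lemma}

\begin{proof}
Let $\xi\in B$ be the boundary point of the walk, and let $W=(g_1,\ldots,g_n)$. Given $W$, the point $x_0$ has law $Z_n\nu$. Hence, given $x_0$, the law of $W$ has density $f_{x_0}(Z_n)$ with respect to $\mu^{\otimes n}$. The mutual information of $W$ and $x_0$ is therefore $\E\varphi(Z_n)=nh_\mu(X,\nu)$. The same formulas hold for $\xi$.

Given the whole walk, $x_0$ has law $\lim_n Z_n\nu$, which depends only on $\xi$. So $W,\xi,x_0$ is a Markov chain, and our hypothesis is the case of equality in the data processing inequality. It follows that $W$ has the same conditional law given $x_0$ as given $\xi$. As $\mu$ is generating,
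\begin{align*}
f_{x_0}(g)=\frac{dg\nu_B}{d\nu_B}(\xi)\qquad\text{for all }g\in G,\text{ almost surely.}
\end{align*}
The functions on the right span a dense subspace of $L^1(B)$, because the Furstenberg transform is injective on $L^\infty(B)$. Thus $\xi$ is a function of $x_0$. This function matches the Radon-Nikodym derivatives, and it is equivariant by Eq.~\ref{eq cocycle}. If $X$ is a factor of $B$, then $x_0$ is also a function of $\xi$.
\end{proof}

\subsection{An Abramov formula}

The following formula is proved in~\cite{HLT} for return times to finite index subgroups. Forghani~\cite{Fo} treats general stopping times. We need only the bounded case.

\begin{lemma}\label{lemma abramov}
Let $\tau\ge1$ be a bounded stopping time, and let $\theta$ be the law of $Z_\tau$. Then $\theta*\nu=\nu$, and
\begin{align*}
\E[\tau]\cdot h_\mu(X,\nu)=\sum_g\theta(g)\varphi(g)\le H(\theta).
\end{align*}
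\end{lemma}

\begin{proof}
For measurable $Y\subset X$, the sequence $Z_n\nu(Y)$ is a martingale. Integrating Eq.~\ref{eq cocycle} gives
\begin{align*}
\sum_{g'}\mu(g')\varphi(gg')=\varphi(g)+h_\mu(X,\nu),
\end{align*}
so $\varphi(Z_n)-nh_\mu(X,\nu)$ is a martingale too. Optional stopping yields both equalities. The inequality follows from $\varphi(g)\le-\log\theta(g)$.
\end{proof}

\subsection{Random quotients of hyperbolic groups}

Let $\CC$ be the class of non-elementary hyperbolic groups of geometric dimension at most two. These groups are torsion-free and have exponential growth. The centralizer of a nontrivial element is cyclic and undistorted. The class contains two-generated groups with property (T), namely random groups at any density in $(1/3,1/2)$~\cite{Gr,Ol05,Zu,KK}.

\begin{theorem}[Ollivier]\label{thm ollivier}
Let $G\in\CC$. Let $\A\subset G\setminus\{e\}$ be a symmetric generating set with $K$ elements, and let $\lambda$ be the spectral radius of the simple random walk on $(G,\A)$. Fix $0<d<-\log_K\lambda$. Choose $K^{d\ell}$ words independently and uniformly among all $K^\ell$ words of length $\ell$ in $\A$. With probability tending to one as $\ell\to\infty$, the quotient of $G$ by these words belongs to $\CC$.
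\end{theorem}

See~\cite[Theorem 4]{Ol04} and~\cite[Theorem 40]{Ol05}. That dimension two passes to the quotient is recorded in~\cite[\S II.2]{Ol05}, where it is used, as it will be here, to iterate random quotients.

We estimate $\lambda$ by the rapid decay property of hyperbolic groups.

\begin{theorem}[Jolissaint~\cite{Jo}, de la Harpe~\cite{dlH}]\label{thm rd}
For a hyperbolic group $G$ with a word metric, there is a constant $C$ such that convolution by any function $F$ supported in the ball of radius $R$ has norm at most $C(1+R)^C\|F\|_2$ on $\ell^2(G)$.
\end{theorem}

\section{Construction of the group}\label{sec construction}

Each stage of the construction chooses an alphabet and then imposes random relations in it.

\subsection{One alphabet for all walks}

Let $G\in\CC$, let $S$ be a finite symmetric generating set containing $e$, and let $0<\delta\le1/10$. For a large number $\kappa$, put $T=\lceil(\log\kappa)^2\rceil$ and
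\begin{align*}
D=\big\{\gamma\in G\,;\ p^j(\gamma)\ge1/\kappa\text{ for some probability measure $p$ on $S$ and some }0\le j\le T\big\}.
\end{align*}
Here $p^j$ is a convolution power, so $e\in D$. Let $M$ be the largest size of a fiber of the map $\gamma\mapsto\gamma^{-1}g\gamma$ on $DS$, over all $g\in S\setminus\{e\}$.

\begin{lemma}\label{lemma alphabet}
For all sufficiently large $\kappa$ there is a symmetric generating set $\A\subset G\setminus\{e\}$, of size $K\in[\kappa,\kappa^2]$, such that:
\begin{enumerate}
\item[(a)] $\A\cup\{e\}$ contains $\gamma$ and $\gamma^{-1}g\gamma$ for all $\gamma\in DS$ and $g\in S$;
\item[(b)] the spectral radius of $(G,\A)$ is less than $K^{-(1-\delta)/2}$;
\item[(c)] $2TM/\kappa\le K^{-1+\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We bound $|D|$ by the method of types from universal coding. For a word in $S^j$, the probability $p^{\otimes j}$ of the word is largest when $p$ is its empirical distribution. There are at most $(j+1)^{|S|}$ empirical distributions, and the words having a given one contribute at most $1$ in total. Therefore
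\begin{align*}
\sum_{\gamma\in G}\sup_p p^j(\gamma)\le(j+1)^{|S|},\qquad\text{and so}\qquad |D|\le\kappa(T+1)^{|S|+1}.
\end{align*}

Take the nontrivial elements required by (a), together with their inverses. They include $S\setminus\{e\}$, and they lie in the ball of radius $2T+3$ for $S$. By exponential growth this ball has far more than $\kappa$ elements, so we may add inverse pairs from it to ensure $K\ge\kappa$. Then
\begin{align*}
\kappa\le K\le\kappa(\log\kappa)^{O(1)},
\end{align*}
where implied constants depend only on $G$ and $S$.

Theorem~\ref{thm rd} bounds the spectral radius by $(\log\kappa)^{O(1)}K^{-1/2}$, which gives (b). A fiber in the definition of $M$ lies in a coset of the centralizer of $g$ and has diameter at most $2T+2$. Hence $M=O(T)$, which gives (c).
\end{proof}

\subsection{The relations}

Let $n$ be a multiple of $4$ such that $\delta n$ is an integer, and set
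\begin{align*}
N=K^{(1-\delta)n},\qquad n'=(1-6\delta)n.
\end{align*}
Choose $N$ pairs $(w_i,w_i')$ independently and uniformly in $\A^n\times\A^n$. In the next lemma, products of sets of words denote concatenation. Call $Q\subset\A$ {\it large} if $|Q|\ge K^{1-2\delta}$.

\begin{lemma}\label{lemma random}
With $K$ and $\delta$ fixed, the following hold with probability tending to one as $n\to\infty$.
\begin{enumerate}
\item[(a)] For every large $Q$ and every $s\in\A$, some $i$ satisfies $w_i\in sQ^{n-1}$ and $w_i'\in Q^n$.
\item[(b)] For every large $Q$ and every $V\subset\A^{n'}$ with $|V|\ge K^{(1-2\delta)n'}$, at least $\frac12NK^{-4\delta n}$ indices $i$ satisfy $w_i,w_i'\in Q^{6\delta n}V$.
\item[(c)] For every $U\subset\A^{3n/4}$, the number of $i$ for which both $w_i$ and $w_i'$ begin with a word of $U$ is at most
\begin{align*}
n^2|U|+6N|U|^2K^{-3n/2}.
\end{align*}
\end{enumerate}
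\end{lemma}

The proof is in Appendix~\ref{appendix}. The words $w_i(w_i')^{-1}$ are independent and uniform of length $2n$, and their number corresponds to the density $d=(1-\delta)/2$. By Lemma~\ref{lemma alphabet}(b), Theorem~\ref{thm ollivier} applies at this density. So for large $n$ we can choose the pairs in such a way that the conclusions of Lemma~\ref{lemma random} hold and the quotient of $G$ by the relations $w_i=w_i'$ belongs to $\CC$.

\subsection{The limit}

Start with a two-generated group $G_0\in\CC$ with property (T). Given a quotient $G_k\in\CC$ of $G_0$, carry out the preceding construction with $G=G_k$ and the following choices:
\begin{itemize}
\item $S_k$ is the image in $G_k$ of the ball of radius $k+1$ in $G_0$;
\item $\delta_k=1/(k+10)$;
\item $\kappa_k$ is so large that Lemma~\ref{lemma alphabet} applies and $\kappa_k^{\delta_k}\ge k+2$;
\item $n_k$ is a sufficiently large multiple of $4(k+10)$.
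\end{itemize}
Call the resulting quotient $G_{k+1}$, and let $\Gamma$ be the direct limit of
\begin{align*}
G_0\to G_1\to G_2\to\cdots.
\end{align*}

The group $\Gamma$ is infinite. Otherwise it would be finitely presented, and hence equal to some $G_k$. It is torsion-free, since a relation $g^m=e$ in $\Gamma$ already holds in some $G_k$. As a quotient of $G_0$, it is two-generated and has property (T). In particular it is non-amenable, so all of its finitely supported generating measures have positive entropy.

From now on we omit the index $k$ from the data of stage $k$. Thus, as $k\to\infty$,
\begin{equation}\label{eq limits}
\delta\to0,\qquad K^\delta\to\infty,\qquad n\to\infty,
\end{equation}
and $K^\delta\ge2$ at every stage. We write $L=\log K$. Words in $\A$ act on $\Gamma$-spaces through their images in $\Gamma$.

\section{Hitting measures and stabilizers}\label{sec hitting}

Fix a finitely supported generating measure $\mu$ on $\Gamma$. Removing an atom at $e$ and renormalizing does not change the stationary spaces or the boundary, and it multiplies all entropies by one constant. So we assume $\mu(e)=0$.

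Lift each element of $\supp\mu$ to $G_0$. For large $k$ this gives a measure $\tilde\mu$ on $S\setminus\{e\}\subset G_k$, and a walk $\tilde Z_j$ on $G_k$ that projects to $Z_j$. The stopping rule below is a version of Tunstall's variable-length parsing in source coding.

\begin{lemma}\label{lemma hitting}
There are $c,C>0$, depending only on $\mu$, with the following property. For every large $k$ there is a stopping time $\tau\ge1$ with
\begin{align*}
cL\le\tau\le CL,
\end{align*}
such that the law $\theta$ of $\tilde Z_\tau$ is supported in $\A\cap DS$ and satisfies
\begin{align*}
\max_\gamma\theta(\gamma)\le 2T/\kappa\le K^{-1+\delta}.
\end{align*}
\end{lemma}

\begin{proof}
Let
\begin{align*}
\sigma=\min\{j\,;\ \tilde\mu^j(\tilde Z_j)<1/\kappa\}.
\end{align*}
Put $\tau=\sigma$ if $\tilde Z_\sigma\ne e$, and $\tau=\sigma+1$ otherwise. If $m$ is the smallest nonzero weight of $\mu$, then
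\begin{align*}
m^j\le\tilde\mu^j(\tilde Z_j)\le\max_{g\in\Gamma}\mu^j(g).
\end{align*}
The right side decays exponentially, at a rate that does not involve $k$. Thus $\sigma$ lies between two positive constant multiples of $\log\kappa$. Since $\kappa\le K\le\kappa^2$, the bounds on $\tau$ follow. Moreover $\sigma\le T$ for large $k$.

We have $\tilde Z_{\sigma-1}\in D$, so $\tilde Z_\sigma\in DS$. If $\tilde Z_\sigma=e$, then $\tilde Z_\tau\in S\setminus\{e\}$. In both cases $\tilde Z_\tau\in DS\setminus\{e\}\subset\A$.

Finally, the event $\{\sigma=j,\ \tilde Z_j=\gamma\}$ is either empty or has probability at most $\tilde\mu^j(\gamma)<1/\kappa$. Hence $\pp[\tilde Z_\sigma=\gamma]\le T/\kappa$ for every $\gamma$, and
\begin{align*}
\theta(\gamma)\le\pp[\tilde Z_\sigma=\gamma]+\pp[\tilde Z_\sigma=e]\le 2T/\kappa.
\end{align*}
The last inequality of the lemma follows from Lemma~\ref{lemma alphabet}(c).
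\end{proof}

By Lemma~\ref{lemma abramov}, every $(\Gamma,\mu)$-stationary space is $\theta$-stationary. This is already enough to control stabilizers.

\begin{lemma}\label{lemma free}
The group $\Gamma$ is simple, and every ergodic $(\Gamma,\mu)$-stationary space other than a point is essentially free.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma random}(a), every large subset of $\A$ generates $\Gamma$.

Fix $g\in\Gamma\setminus\{e\}$ and a lift of it to $G_0$. For large $k$ the lift gives an element $\tilde g\in S\setminus\{e\}$. Let $\gamma$ have law $\theta$. Then $\gamma^{-1}\tilde g\gamma$ is a random letter of $\A$, and it takes each value with probability at most $2TM/\kappa\le K^{-1+\delta}$. So if a subgroup $\Lambda\le\Gamma$ satisfies
\begin{equation}\label{eq subgroup}
\pp[\gamma^{-1}g\gamma\in\Lambda]\ge K^{-\delta},
\end{equation}
then it contains the image of a large set of letters, and $\Lambda=\Gamma$. This applies to any normal subgroup containing $g$. Hence $\Gamma$ is simple.

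Now suppose that $g$ fixes a set of measure $a>0$ in an ergodic stationary space $(X,\nu)$. As $\theta*\nu=\nu$,
\begin{align*}
\int_X\pp[\gamma^{-1}g\gamma x=x]\,d\nu(x)=a.
\end{align*}
The integrand is at least $a/2$ on a set of positive measure. Choose $k$ with $K^{-\delta}\le a/2$. The stabilizer of each point of this set satisfies Eq.~\ref{eq subgroup}, so these points are fixed by all of $\Gamma$. By ergodicity, $X$ is a point.
\end{proof}

\section{The entropy dichotomy}\label{sec dichotomy}

Let $(X,\nu)$ be an ergodic $(\Gamma,\mu)$-stationary space with $\alpha=h_\mu(X,\nu)>0$, and write $h=h(\Gamma,\mu)$. We must show that $\alpha=h$. For large $k$, take $\tau$ and $\theta$ from Lemma~\ref{lemma hitting} and define
\begin{align*}
\beta=\frac{\E[\tau]\,\alpha}{L}.
\end{align*}
Apply Lemma~\ref{lemma abramov} to the boundary. The image of $\theta$ in $\Gamma$ has at most $K$ atoms, so $\E[\tau]\,h\le L$. Together with $\tau\ge cL$, this gives
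\begin{equation}\label{eq beta}
c\alpha\le\beta\le\alpha/h\le1.
\end{equation}
It is therefore enough to prove that $\beta\to1$ as $k\to\infty$.

For a word $v=s_1\cdots s_j$ in $\A$, write $\theta(v)=\theta(s_1)\cdots\theta(s_j)$. Although $\theta$ changes with $k$, the cocycle along its words concentrates at a uniform rate.

\begin{lemma}\label{lemma concentration}
Let $v\in\A^j$ have law $\theta^{\otimes j}$, and let $x$ be independent of $v$ with law $\nu$. Then
\begin{align*}
\frac{\rho(v,x)}{jL}-\beta\longrightarrow0
\end{align*}
in probability as $j\to\infty$, uniformly over large $k$.
\end{lemma}

\begin{proof}
Use the coupling $(g_i,x_i)$ of Section~\ref{sec prelim}. Let $\tau_1<\tau_2<\cdots$ be obtained by applying the rule $\tau$ repeatedly, each time to the unused increments. The first $j$ blocks of increments form a word of law $\theta^{\otimes j}$. The event $\{\tau_j=m\}$ depends only on $g_1,\ldots,g_m$, so $x_{\tau_j}$ is independent of this word and has law $\nu$. Thus $\rho(v,x)$ is distributed as $\rho(Z_{\tau_j},x_{\tau_j})$.

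Since $j\le\tau_j\le CjL$,
\begin{align*}
\left|\frac{\rho(Z_{\tau_j},x_{\tau_j})}{jL}-\beta\right|
\le C\sup_{m\ge j}\left|\frac{\rho(Z_m,x_m)}{m}-\alpha\right|
+\alpha\,\frac{|\tau_j-j\E[\tau]|}{jL}.
\end{align*}
The first term does not depend on $k$, and it tends to zero by Eq.~\ref{eq birkhoff}. The second has mean square at most $\alpha^2C^2/j$.
\end{proof}

Fix $0<\eps<c\alpha/28$. Write each $v\in\A^{n'}$ as $v=v_0z$, where $z$ consists of the last $n/4$ letters. For $x\in X$, let $V_x$ be the set of $v$ such that
\begin{equation}\label{eq typical}
|\rho(v,x)-\beta n'L|\le\eps nL,\qquad
|\rho(z,x)-\tfrac14\beta nL|\le\eps nL,\qquad
\theta(v_0)\ge\tfrac1{100}K^{-|v_0|}.
\end{equation}
Let
\begin{align*}
Q=\{s\in\A\,;\ \theta(s)\ge1/(2K)\},\qquad W_x=Q^{6\delta n}V_x\subset\A^n.
\end{align*}
The initial letters of a word in $W_x$ are chosen without reference to $x$. This is what allows us to find many relations in $W_x$, even though $X$ may depend on the relations. Define
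\begin{align*}
E_i=\{x\in X\,;\ w_i,w_i'\in W_x\}.
\end{align*}

\begin{lemma}\label{lemma many}
For large $k$,
\begin{align*}
\sum_{i=1}^N\nu(E_i)\ge\tfrac14NK^{-4\delta n}.
\end{align*}
\end{lemma}

\begin{proof}
Sample $(v,x)$ from $\theta^{\otimes n'}\times\nu$. The third condition in Eq.~\ref{eq typical} fails with probability at most $1/100$. By Lemma~\ref{lemma concentration}, the other two fail with probability tending to zero. Hence, for large $k$, the set of $x$ with $\theta^{\otimes n'}(V_x)\ge1/2$ has measure at least $1/2$. For such $x$, the bound $\theta\le K^{-1+\delta}$ gives
\begin{align*}
|V_x|\ge\tfrac12K^{(1-\delta)n'}\ge K^{(1-2\delta)n'}.
\end{align*}
In the same way, $\theta(Q)\ge1/2$ shows that $Q$ is large. By Lemma~\ref{lemma random}(b), each such $x$ belongs to at least $\frac12NK^{-4\delta n}$ of the sets $E_i$. Integrating over $x$ proves the claim.
\end{proof}

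We next define the plausible pasts of a point $y\in X$. Put $t=\frac34(1-\beta)+5\eps$ and
\begin{align*}
U_y=\{u\in\A^{3n/4}\,;\ \theta(u)f_y(u)\ge K^{-tn}\}.
\end{align*}
The measure $\nu$ is stationary for every power of $\theta$. So Eq.~\ref{eq sum} gives $\sum_u\theta(u)f_y(u)=1$, and
\begin{equation}\label{eq size}
|U_y|\le K^{tn}.
\end{equation}

\begin{lemma}\label{lemma past}
For large $k$ the following holds. If $w\in W_x$ and $y=wx$, then
\begin{align*}
f_y(w)\le K^{(\beta+2\eps)n},
\end{align*}
and $w$ begins with a word of $U_y$.
\end{lemma}

\begin{proof}
Write $w=qv=uz$, with $q\in Q^{6\delta n}$, $v=v_0z\in V_x$ and $u=qv_0$. Each letter of $Q$ is a product of at most $CL$ elements of $\supp\mu$. By Eq.~\ref{eq lipschitz},
\begin{align*}
|\rho(q,\cdot)|\le6C_0C\delta nL.
\end{align*}
Take $k$ so large that $6C_0C\delta\le\eps$ and $6\delta\le\eps$. Since $\rho(w,x)=\rho(q,vx)+\rho(v,x)$ and $\beta\le1$, Eq.~\ref{eq typical} yields
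\begin{align*}
(\beta-3\eps)nL\le\rho(w,x)\le(\beta+2\eps)nL.
\end{align*}
The upper bound is the first claim. The lower bound gives
\begin{align*}
\log f_y(u)=\rho(u,zx)=\rho(w,x)-\rho(z,x)\ge\big(\tfrac34\beta-4\eps\big)nL.
\end{align*}
Also, for large $k$,
\begin{align*}
\theta(u)\ge\tfrac1{100}(2K)^{-6\delta n}K^{-|v_0|}
=\tfrac1{100}\,2^{-6\delta n}K^{-3n/4}\ge K^{-(3/4+\eps)n}.
\end{align*}
Multiplying the last two estimates shows that $u\in U_y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
The algebraic properties of $\Gamma$ and the positivity of $h$ were established in Section~\ref{sec construction} and Lemma~\ref{lemma free}. The point and the boundary are ergodic spaces with entropies $0$ and $h$. It remains to show that $\alpha=h$.

Let $u_i$ and $u_i'$ be the first $3n/4$ letters of $w_i$ and $w_i'$. If $x\in E_i$, then the relation $w_i=w_i'$ shows that $w_ix$ and $w_i'x$ are the same point $y$. By Lemma~\ref{lemma past}, both $u_i$ and $u_i'$ belong to $U_y$, and $f_y(w_i)\le K^{(\beta+2\eps)n}$. Consequently
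\begin{align*}
\nu(E_i)=\int_{w_iE_i}f_y(w_i)\,d\nu(y)
\le K^{(\beta+2\eps)n}\,\nu\{y\,;\ u_i,u_i'\in U_y\}.
\end{align*}
Sum over $i$. On the left use Lemma~\ref{lemma many}. On the right apply Lemma~\ref{lemma random}(c) to each $U_y$, and then Eq.~\ref{eq size}. We obtain
\begin{align*}
\tfrac14NK^{-4\delta n}\le K^{(\beta+2\eps)n}\Big(n^2K^{tn}+6NK^{(2t-3/2)n}\Big).
\end{align*}
Substituting $N=K^{(1-\delta)n}$ and the value of $t$, and using $5\delta\le\eps$, this becomes
\begin{equation}\label{eq final}
\tfrac14\le n^2K^{(8\eps-(1-\beta)/4)n}+6K^{(13\eps-\beta/2)n}.
\end{equation}
By Eq.~\ref{eq beta} we have $\beta\ge c\alpha>28\eps$, so the second term is at most $6K^{-\eps n}$. If $\beta\le1-36\eps$, the first term is at most $n^2K^{-\eps n}$. Both bounds tend to zero by Eq.~\ref{eq limits}. Hence $\beta>1-36\eps$ for all large $k$.

Eq.~\ref{eq beta} now gives $\alpha/h>1-36\eps$. As $\eps$ can be taken arbitrarily small, $\alpha=h$.
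\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm structure}]
Part (a) follows from Theorem~\ref{thm main} and Lemma~\ref{lemma maximal}, and part (b) is Lemma~\ref{lemma free}.

A factor of the boundary with an invariant measure is a point, since the Furstenberg transform sends all of its bounded functions to constants. Any other factor has entropy $h$, and is the whole boundary by Lemma~\ref{lemma maximal}.

Finally, consider an ergodic stationary measure on the space of subgroups of $\Gamma$. If it is a point mass, the subgroup is normal, and so it is $\{e\}$ or $\Gamma$. Otherwise the action is essentially free. Every subgroup is fixed under conjugation by its own elements, so the random subgroup is then trivial. The general case follows by ergodic decomposition.
\end{proof}

\section{Hyperbolic groups}\label{sec hyperbolic}

We deduce Corollary~\ref{cor hyperbolic} by compactness. Let $\mu$ be a finitely supported symmetric generating measure on $G_0$, and use the same letter for its images in $G_k$ and $\Gamma$. Put $h=h(\Gamma,\mu)$.

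Entropy does not increase under quotients. For fixed $j$, the entropy $H(\mu^j)$ is the same in $G_k$ as in $\Gamma$ once $k$ is large. Hence $h(G_k,\mu)$ decreases to $h$. It therefore suffices to show that, for each $\eps>0$ and all large $k$, the spectrum of $(G_k,\mu)$ misses the interval $(0,h-\eps]$.

Suppose instead that, along a subsequence, there are ergodic $(G_k,\mu)$-stationary spaces $(X_k,\nu_k)$ with entropy in this interval. Let $\mathcal H$ be the compact space of positive $\mu$-harmonic functions $f$ on $G_0$ with $f(e)=1$. The group $G_0$ acts on it continuously by
\begin{align*}
(gf)(\gamma)=f(g^{-1}\gamma)/f(g^{-1}).
\end{align*}
The map $x\mapsto f_x$ is equivariant. It sends $\nu_k$ to a stationary measure $m_k$ on $\mathcal H$ satisfying
\begin{equation}\label{eq rn}
\frac{dgm_k}{dm_k}(f)=f(g),\qquad
h_\mu(X_k,\nu_k)=\int_{\mathcal H}\sum_g\mu(g)f(g)\log f(g)\,dm_k(f).
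\end{equation}

Pass to a subsequence along which $m_k$ converges weakly to a measure $m$. The first identity in Eq.~\ref{eq rn} persists for $m$, and the second shows that $m$ has entropy at most $h-\eps$. An element that is trivial in $\Gamma$ fixes $m_k$-almost every point for large $k$. Its fixed set is closed, so it fixes $m$-almost every point. Thus $m$ is $(\Gamma,\mu)$-stationary.

By Theorem~\ref{thm main}, a positive proportion of the ergodic components of $m$ are invariant. Ergodic components have the same Radon-Nikodym derivatives as $m$, so the invariant ones are supported on the constant function $\mathbf 1$. Hence $m(\{\mathbf 1\})>0$.

Choose continuous functions $\psi_j:\mathcal H\to[0,1]$ converging pointwise to the indicator of $\{\mathbf 1\}$. As $j\to\infty$, we have $\int\psi_j^2\,dm\to m(\{\mathbf 1\})$, and for each $g\in\supp\mu$,
\begin{align*}
\int_{\mathcal H}\Big|\psi_j(g^{-1}f)\sqrt{f(g)}-\psi_j(f)\Big|^2dm(f)\longrightarrow0.
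\end{align*}
The integrands are continuous. So, taking first $j$ and then $k$ large, the function $x\mapsto\psi_j(f_x)$ is an almost invariant vector in the Koopman representation of $G_0$ on $L^2(X_k,\nu_k)$. Property (T) provides an invariant unit vector. Its squared modulus is the density of an invariant probability measure, which equals $\nu_k$ by ergodicity. This contradicts $h_\mu(X_k,\nu_k)>0$ and proves the corollary.\qed

\appendix

\section{A lemma on random pairs of words}\label{appendix}

We prove Lemma~\ref{lemma random}. The numbers $K$ and $\delta\le1/10$ are fixed, and $N=K^{(1-\delta)n}$. For a binomial random variable $Y$ with mean $a$, Chernoff's bounds state that
\begin{align*}
\pp[Y<a/2]\le e^{-a/8},\qquad \pp[Y\ge b]\le2^{-b}\quad\text{for }b\ge6a.
\end{align*}

\medskip
\noindent{\bf Part (a).} Given $Q$ and $s$, each index has the required property with probability at least $K^{-4\delta n-1}$. The probability that none has it is at most $\exp(-K^{(1-5\delta)n-1})$. There are at most $K2^K$ choices of $Q$ and $s$, so a union bound applies.

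\medskip
\noindent{\bf Part (b).} Given $Q$ and $V$, the set $Q^{6\delta n}V$ has at least $K^{(1-2\delta)n}$ elements. The number of indices with both words in this set is binomial, with mean at least $NK^{-4\delta n}=K^{(1-5\delta)n}$. The total probability of failure is therefore at most
\begin{align*}
2^{K+K^{(1-6\delta)n}}\exp\big(-\tfrac18K^{(1-5\delta)n}\big),
\end{align*}
which tends to zero.

\medskip
\noindent{\bf Part (c).} Given $U$ with $|U|=j\ge1$, the number of indices in question is binomial with mean $Nj^2K^{-3n/2}$. By the second Chernoff bound, it exceeds the stated quantity with probability at most $2^{-n^2j}$. There are at most $K^{nj}$ sets of size $j$, and
\begin{align*}
\sum_{j\ge1}\big(K^n2^{-n^2}\big)^j\longrightarrow0.
\end{align*}
This completes the proof.\qed

\end{document}
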